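\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mk}{\mathfrak}
\newcommand{\wti}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Index}{index}
\DeclareMathOperator{\nul}{nullity}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\title{Connected min-max minimal hypersurfaces for arbitrary metrics}
\author{Claude}
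\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension $3$, $4$ or $6$ contains, for each large integer $p$, a connected, two-sided, embedded minimal hypersurface with $\Index\le p\le\Index+\nul$ whose area, counted with multiplicity one, is asymptotic to the $p$-width. No genericity or curvature assumption is made. The same holds in dimensions $5$ and $7$ in the absence of one explicit type of degenerate stable hypersurface. The proof rests on a linear upper bound for the cohomological index of the part of the Allen--Cahn attractor that does not cross some stable minimal hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

For generic metrics, min-max theory now provides a Morse theory for the area functional. If $(M^{n+1},g)$ is closed, $3\le n+1\le 7$ and $g$ is bumpy, then by the work of Marques--Neves \cite{MN21}, Chodosh--Mantoulidis \cite{CM20} and Zhou \cite{Zhou}, each width $\omega_p$ is the area of a two-sided minimal hypersurface of Morse index $p$. Two difficulties stand between this theorem and a statement about individual hypersurfaces in a given manifold. The first is multiplicity. Wang--Zhou \cite{WZ} found non-bumpy spheres whose second width is achieved only by a stable sphere counted twice. The second is that area and index may be shared among many components, even for bumpy metrics. Song's proof of Yau's conjecture \cite{Song} covers all metrics, but it does not prescribe the area or the index of the hypersurfaces it finds. In this paper we show that for large $p$ both difficulties can be overcome, at the cost of a lower order error in the area.

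\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$ be any closed connected Riemannian manifold of dimension $n+1\in\{3,4,6\}$. There is $C=C(M,g)$ such that for every sufficiently large integer $p$ there exists a connected, two-sided, closed, embedded minimal hypersurface $\Sigma_p$ with
\begin{equation}\label{eq:main}
\Index(\Sigma_p)\le p\le \Index(\Sigma_p)+\nul(\Sigma_p),\qquad \omega_{p-k}\le |\Sigma_p|\le\omega_p,
\end{equation}
where $k=\lceil Cp^{\frac1{n+1}}\rceil$. Moreover, $\Sigma_p$ intersects every closed embedded minimal hypersurface of $M$.
\end{theorem}

Here $|\Sigma|$ is the area of $\Sigma$ and $\{\omega_p\}$ is the volume spectrum of $(M,g)$. By the Weyl law of Liokumovich--Marques--Neves \cite{LMN},
\[ \lim_{p\to\infty}p^{-\frac1{n+1}}|\Sigma_p|=a(n)\Vol(M,g)^{\frac n{n+1}}. \]
On average the error is much smaller. Summing \eqref{eq:main} gives $\sum_{p\le P}(\omega_p-|\Sigma_p|)=O(P^{2/(n+1)})$, so $\omega_p-|\Sigma_p|\to0$ along a set of integers of density one.

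\medskip
In dimensions $5$ and $7$ one borderline case remains. A stable minimal hypersurface $S$ is the central leaf of a canonical local foliation $\{S_t\}$; see Section \ref{sec:collapse}. We call $S$ \emph{resonant} if $n$ is even and
\[ |S_t|=|S_0|-c_0t^n+O(|t|^{n+1})\quad\text{for some }c_0>0. \]
Stability then forces $n\ge4$. Thus Theorem \ref{thm:main} is a special case of the next result.

\begin{theorem}\label{thm:general}
Let $(M^{n+1},g)$ be closed and connected, $3\le n+1\le7$. There is $C=C(M,g)$ such that for every sufficiently large $p$, with $k=\lceil Cp^{\frac1{n+1}}\rceil$, at least one of the following holds:
\begin{enumerate}
\item there is a hypersurface $\Sigma_p$ with all the properties in Theorem \ref{thm:main};
\item $m|S|\in[\omega_{p-k},\omega_p]$ for an integer $m$ and a resonant hypersurface $S$ that intersects every closed embedded minimal hypersurface.
\end{enumerate}
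\end{theorem}

In the spheres of \cite{WZ} the only stable hypersurface loses area at order $t^{2n}$, so the first alternative holds there in every dimension. Resonant hypersurfaces are degenerate, so we also obtain a connected version of the Morse index theorem.

\begin{corollary}
If $3\le n+1\le7$ and $g$ is bumpy, then every large integer $p$ is the Morse index of a connected, two-sided, embedded minimal hypersurface of area $(1+o(1))\omega_p$.
\end{corollary}

\begin{corollary}
Every closed oriented Riemannian three-manifold contains connected embedded minimal surfaces $\Sigma_p$, for all large $p$, with area $(1+o(1))\omega_p$ and genus at least $cp$, where $c=c(M,g)>0$.
\end{corollary}
\begin{proof}
By Ejiri--Micallef \cite{EM}, $\Index(\Sigma_p)+\nul(\Sigma_p)\le C(|\Sigma_p|+\operatorname{genus}(\Sigma_p))$. The left side is at least $p$, and $|\Sigma_p|=O(p^{1/3})$.
\end{proof}

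The closest earlier results on connected hypersurfaces are the following. For bumpy metrics, Chodosh--Mantoulidis \cite{CM21} showed that either there are stable hypersurfaces of unbounded area, or some component of the $p$-th min-max hypersurface has area at least $cp^{1/(n+1)}$. For general metrics, Stevens--Sun \cite{StS} obtained connected minimal hypersurfaces of unbounded area unless there are uncountably many stable ones of bounded area. Neither result locates the area or the index as in \eqref{eq:main}.

\begin{remark}
By \cite{WZ}, one cannot ask for $|\Sigma_p|=\omega_p$ for every $p$. We do not know whether this equality can be arranged for all large $p$, nor whether the second alternative in Theorem \ref{thm:general} can be dropped. For $n=2$ the proof uses only published results. For $n\ge3$ it also uses recent preprints, on Allen--Cahn multiplicity one \cite{FS,LLW} and on the stable Bernstein problem \cite{CLMS,Maz,HLW}.
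\end{remark}

\subsection*{Idea of the proof}
First let the metric be generic. A disconnected minimal hypersurface always fails to cross some stable minimal hypersurface $\Gamma$. We carry out min-max relative to all such non-crossing configurations. For this we use the attractor of the Allen--Cahn flow, which has one cell for each equilibrium. Its part below energy $a$ has cohomological index of order $a^{n+1}$, by the Weyl law. The key estimate, Theorem \ref{thm:key}, says that the cells of the non-crossing equilibria form a closed invariant set of index only $O(a)$. Indeed, each function in this set has a sign on a whole hypersurface near some $\Gamma$. By curvature estimates such hypersurfaces contain graphical disks of a definite size, and there is only enough energy for $O(a)$ alternations of sign between these disks. The bound does not depend on the number of stable hypersurfaces, and it is locally uniform in the metric. It follows that some crossing equilibrium has Morse index $p$ and nearly optimal energy.

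For an arbitrary metric we pass to a limit, and we must prevent the connected hypersurfaces from collapsing onto a degenerate stable hypersurface $S$. Heuristically, necks between sheets at distance $d$ cost area $d^n$ (up to a logarithm if $n=2$), while separating the sheets gains $|S_0|-|S_d|$. The gain dominates in the catenoid estimate of Ketover--Marques--Neves \cite{KMN}, and the cost dominates in \cite{WZ}. We show that whenever the two have different orders, a suitable choice of approximating metrics rules out collapse, for any multiplicity and any index bound.

Playing a linear bound against the growth of the volume spectrum is an idea of Marques--Neves \cite{MN17} and Song \cite{Song}. Min-max hypersurfaces meeting a prescribed concave region were constructed by Montezuma \cite{Mon}. For Morse theory and flow lines of the Allen--Cahn energy, see Smith \cite{Smi} and Chen--Gaspar \cite{CG}.

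\subsection*{Outline}
Section \ref{sec:collapse} studies collapse onto a stable hypersurface. In Section \ref{sec:proof} we state the key estimate and deduce Theorem \ref{thm:general} from it. The estimate is proved in Section \ref{sec:index}. Appendix \ref{app:flow} contains the facts we need about the Allen--Cahn flow, and Appendix \ref{app:generic} a transversality lemma.

\section{Collapsing analysis}\label{sec:collapse}

Throughout, $2\le n\le 6$, and minimal hypersurfaces are closed, smooth and embedded. For a connected hypersurface $S$, let $\wti S$ be $S$ if $S$ is two-sided, and its two-sided double cover otherwise. Let $\mc S(g)$ be the set of connected minimal hypersurfaces $S$ for which $\wti S$ is stable, and let $\mc S_b(g)=\{S\in\mc S(g):|S|\le b\}$. A metric is \emph{bumpy} if no closed immersed minimal hypersurface has a non-zero Jacobi field. We use two known facts.

\begin{enumerate}[(I)]
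\item\label{fact:curv} A two-sided minimal hypersurface that is stable in a small ball $B_\rho(x)$ satisfies $|A|\le C/\rho$ in $B_{\rho/2}(x)$. The constant is independent of the area and uniform for metrics near $g$. For $n=2$ this is due to Schoen \cite{Sch}. For $n=3,4,5,6$ it follows by blow-up from the stable Bernstein theorems \cite{CL,CLMS,Maz,HLW}.
\item\label{fact:sharp} (Sharp \cite[Theorems 2.3 and A.6]{Sharp}.) Let $g_j\to g$ smoothly, and let $\Sigma_j$ be connected and $g_j$-minimal, with bounded area and index at most $p$. A subsequence converges in Hausdorff distance to a connected minimal hypersurface $\Sigma$ of index at most $p$, and as varifolds to $m\Sigma$ for some integer $m\geq1$. If $m=1$ the convergence is smooth. If $m\ge2$ then $\Sigma\in\mc S(g)$.
\end{enumerate}

Fix $S\in\mc S(g)$. If $S$ is one-sided, we work in the double cover of a tubular neighborhood. Let $\lambda_1\ge0$ and $\varphi>0$ be the first eigenvalue and eigenfunction of the Jacobi operator of $\wti S$. This operator is invertible on $\varphi^\perp$. By the implicit function theorem, for each small $t$ there is a unique small $v_t\perp\varphi$ such that the normal graph $S_t$ of $t\varphi+v_t$ has mean curvature $H=c(t)\varphi$ for some number $c(t)$. Here $H$ is the divergence of the upward unit normal. We have $v_t=O(t^2)$ and $c(t)=\lambda_1t+O(t^2)$.

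The leaves $S_t$ and their orthogonal trajectories define the \emph{collar} $\wti S\times(-r_0,r_0)$, in which
\[ g=\phi^2dt^2+g_t,\qquad \phi=\varphi+O(t). \]
In the one-sided case the deck transformation reverses $t$. In both cases $\{t>0\}$ embeds in $M$ and $t^2$ is a function on a neighborhood of $S$. Put $\mk h=\phi H=\partial_t\log\sqrt{\det g_t}$. This is $c(t)$ times a smooth positive function. We also have
\begin{equation}\label{eq:speed}
\tr_{S_t}\nabla^2t=H/\phi=\lambda_1t+O(t^2).
\end{equation}
For every function $f$ and every $n$-plane $\Pi$,
\begin{equation}\label{eq:div}
\dv_\Pi(f\partial_t)=\phi^2\langle\nabla^\Pi f,\nabla^\Pi t\rangle+f\big(\mk h+O(|\nabla^\Pi t|^2)\big).
\end{equation}
Indeed, $\partial_t=\phi^2\nabla t$ and $\dv_\Pi\partial_t=\frac12\tr_\Pi\partial_tg$. The tensor $\partial_tg$ has no mixed components, so the error is quadratic in the tilt of $\Pi$.

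\begin{definition}
We call $S$ a \emph{peak of order $\ell$} if $\ell$ is even and $|S_t|=|S_0|-c_0t^\ell+O(|t|^{\ell+1})$ with $c_0>0$. Equivalently, the leading term of $c(t)$ is a negative multiple of the odd power $t^{\ell-1}$. In this case $\lambda_1=0$ and $\ell\ge4$. A peak of order $n$ is \emph{resonant}. We write $\mc S^-$ for the set of peaks of order less than $n$, and $\mc S^+=\mc S(g)\setminus\mc S^-$.
\end{definition}

\begin{lemma}\label{lem:finite}
For each $b>0$ there is a finite set $\mc F_0\subset\mc S_b(g)$ such that every member of $\mc S_b(g)\setminus\mc F_0$ is disjoint from some member of $\mc F_0\cap\mc S^+$. If $g$ is bumpy, then $\mc S_b(g)$ is finite.
\end{lemma}
\begin{proof}
By (\ref{fact:curv}), any sequence $S^i$ in $\mc S_b(g)$ has a subsequence converging smoothly, possibly with multiplicity, to some $S\in\mc S_b(g)$. So $\mc S_b(g)$ is compact in the Hausdorff distance. For large $i$ the lift of $S^i$ is a union of small minimal graphs over $\wti S$. By the uniqueness of $v_t$, each graph is a leaf $S_t$ with $c(t)=0$.

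Hence each $S$ has a neighborhood in $\mc S_b(g)$ whose other members are disjoint from $S$. There are no other members if $0$ is an isolated zero of $c$, in particular if $S\in\mc S^-$ or $g$ is bumpy. Let $\mc F_0$ consist of the centers of a finite subcover.
\end{proof}

\begin{lemma}\label{lem:between}
Let $\Sigma$ be a disconnected minimal hypersurface and $\Sigma_0$ one of its components. There is $\Gamma\in\mc S(g)$, not a peak, such that $|\Gamma|\le2|\Sigma_0|$ and $\Gamma$ is either a component of $\Sigma$ or disjoint from $\Sigma$.
\end{lemma}
\begin{proof}
Cut $M$ along $\Sigma$. Since $M$ is connected, some piece $N$ has in its boundary a copy of $\wti\Sigma_0$ and at least one other component. Minimize area among boundaries of regions separating this copy from the rest of $\partial N$. As $\partial N$ is minimal, the minimizer is a non-empty, smooth, two-sided minimal hypersurface, and each of its components is interior to $N$ or is a component of $\partial N$. Each component locally minimizes area on at least one side, so it is stable and is not a peak. Let $\Gamma$ be the image in $M$ of one of them.
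\end{proof}

We now choose approximating metrics, by a conformal perturbation of the kind used in \cite{IMN}. Let $\mc F\subset\mc S(g)$ be finite. Choose small disjoint closed balls $B_S$, $S\in\mc F$, such that $B_S$ is centered on $S$ and misses the other members of $\mc F$. Let $\eta_S\ge0$ be smooth, supported in $B_S$, positive at its center, and independent of $t$ near $S$. Writing $t_S$ for the collar coordinate of $S$, set
\begin{equation}\label{eq:gsigma}
g_\sigma=\exp\Big(2\sigma\sum_{S\in\mc F}\pm\,\eta_S\,t_S^2\Big)g,\qquad\sigma\ge0,
\end{equation}
with the sign $\pm$ for $S\in\mc S^\pm$. In a thin collar of $S\in\mc F$, formula \eqref{eq:div} holds for $g_\sigma$, uniformly for small $\sigma$, with $\phi$ multiplied by the conformal factor and $\mk h$ replaced by
\begin{equation}\label{eq:hsigma}
\mk h_\sigma=\mk h\pm2n\sigma\eta_St.
\end{equation}
Thus $S$ is $g_\sigma$-minimal, and the second variation of $\wti S$ in a direction $w$ changes by $\pm2n\sigma\int\eta_Sw^2\varphi^{-2}$. For small $\sigma>0$ it follows that $\wti S$ is strictly stable if $S\in\mc S^+$, and has index one and nullity zero if $S\in\mc S^-$.

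\begin{proposition}[No collapse]\label{prop:nocollapse}
Let $S\in\mc F$ be non-resonant, and let $\sigma_i\ge0$ tend to $0$. Let $\Sigma_i\ne S$ be connected $g_{\sigma_i}$-minimal hypersurfaces with bounded area and index. If $S\in\mc S^+$, assume also that $\Sigma_i\cap S\ne\emptyset$. Then $\Sigma_i$ does not converge to $S$ in Hausdorff distance.
\end{proposition}
\begin{proof}
Suppose that it does. Let $\Sigma$ be a component of the lift of $\Sigma_i$ to the collar, meeting $\wti S$ if $S\in\mc S^+$. Write $\sigma=\sigma_i$ and $d=\max_\Sigma|t|$, so that $0<d\to0$. All constants below are independent of $i$. Integrating \eqref{eq:div} with $f=t$ gives
\begin{equation}\label{eq:virial}
C^{-1}\int_\Sigma|\nabla^\Sigma t|^2\le-\int_\Sigma t\,\mk h_\sigma\le C\int_\Sigma|\nabla^\Sigma t|^2.
\end{equation}
If $S\in\mc S^+$ and $c$ vanishes to order less than $n$, then its leading term is an even power or has a positive coefficient, because $S$ is not a peak of order at most $n$. So the following three cases are exhaustive.

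\medskip
\noindent\emph{Case I: $S\in\mc S^+$ and $tc(t)>0$ on one side of $0$, say for $t>0$.}
By the strong maximum principle $\Sigma$ has points on both sides of $\wti S$. At the maximum of $t$ it touches from below a leaf on which $\mk h_\sigma>0$, by \eqref{eq:hsigma}. This contradicts the maximum principle.

\medskip
\noindent\emph{Case II: $S\in\mc S^+$ and $c(t)=O(|t|^n)$.}
By \eqref{eq:hsigma}, $-t\,\mk h_\sigma\le-t\,\mk h\le Cd^{n+1}$. Hence
\begin{equation}\label{eq:tiltupper}
\int_\Sigma|\nabla^\Sigma t|^2\le Cd^{n+1}.
\end{equation}
Let $q=\frac{4n}{2n-3}$, so that $(n-2)q<2n$. By the Sobolev inequality on minimal hypersurfaces \cite{HS}, there is $v_0>0$ such that $\|f\|_{L^q(\Sigma)}^2\le C\int_\Sigma|\nabla^\Sigma f|^2$ whenever $\{f\ne0\}$ has area at most $v_0$.

Since $\Sigma$ is connected and meets $\wti S$, the interval $t(\Sigma)$ has length at least $d$. Divide it into a large fixed number of equal parts. By the area bound, one part $(t_0-\rho,t_0+\rho)$, with $\rho\ge d/C$, has preimage of area at most $v_0$. The function $f=(\rho-|t-t_0|)_+$ is at least $\rho/2$ on a ball of radius $\rho/C$ centered on $\Sigma$. By the monotonicity formula, $\Sigma$ has area at least $\rho^n/C$ in this ball. Therefore
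\[ d^{\,n+\frac12}=d^{\,2+\frac{2n}q}\le C\|f\|^2_{L^q(\Sigma)}\le C\int_\Sigma|\nabla^\Sigma t|^2, \]
which contradicts \eqref{eq:tiltupper} for small $d$.

\medskip
\noindent\emph{Case III: $S$ is a peak of order $\ell<n$.} (This requires $n\ge5$.)
Let $L$ be a large constant. Take a maximal disjoint family of balls of radius $Ld$ in which $\Sigma_i$ is unstable. Their number is bounded by the index. If $y\in\Sigma_i$ lies outside the doubled balls, then $\Sigma_i$ is stable in $B_{Ld}(y)$, so $|A|\le C/(Ld)$ in $B_{Ld/2}(y)$. Since $|t|\le d$, Taylor's formula along geodesics of $\Sigma$ of length $\sqrt L\,d$ gives $|\nabla^\Sigma t|\le C/\sqrt L$ at $y$ for large $i$. Fix $L$ so that this tilt is small.

After merging nearby balls, we find a bounded number of disjoint balls $B_{2Rd}(x_\alpha)\subset\wti S$, with $R\geq 1$ bounded, such that $\Sigma$ is a covering space over the connected set $\wti S\setminus\bigcup B_{Rd}(x_\alpha)$. The sheets are ordered by $t$. So they are the graphs of a bounded number of functions $u$ with $|u|\le d$ and $|\nabla u|\le1$. By monotonicity, the part of $\Sigma$ over $\bigcup B_{2Rd}(x_\alpha)$ has area at most $Cd^n$.

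Let $\chi$ be a cutoff function on $\wti S$ that vanishes near the smaller balls, equals $1$ outside the larger ones, and satisfies $|\nabla\chi|\le C/d$. For one sheet, put $w=\chi u$ and let $\bar w$ be its mean over $\wti S$. Integrate \eqref{eq:div} over this sheet with $f=\chi(w-\bar w)$. Over the balls the integrand is bounded, and elsewhere $f=t-\bar w$ on the sheet. Thus
\[ \int_{\wti S}|\nabla w|^2\le Cd^n+C\|w-\bar w\|_{L^2(\wti S)}\|\mk h_\sigma\|_{L^2(\Sigma)}. \]
Applying the Poincar\'e inequality on $\wti S$ and summing over the sheets, we get
\[ \int_\Sigma|\nabla^\Sigma t|^2\le Cd^n+C\int_\Sigma\mk h_\sigma^2. \]
By \eqref{eq:hsigma}, $C^{-1}t^{\ell-2}\le-\mk h_\sigma/t\le o(1)$ on $\Sigma$. So $\mk h_\sigma^2\le o(1)(-t\,\mk h_\sigma)$, and \eqref{eq:virial} yields
\[ \int_\Sigma t^\ell\le-C\int_\Sigma t\,\mk h_\sigma\le Cd^n. \]
On the other hand $|\Delta_\Sigma t|\le C(|t|+|\nabla^\Sigma t|)$, so $\Delta_\Sigma t^2\ge-Ct^2$. The mean value inequality gives $d^2\le C\int_\Sigma t^2$, and then H\"older's inequality gives $d^\ell\le C\int_\Sigma t^\ell\le Cd^n$. This is impossible for small $d$, since $\ell<n$.
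\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $W(u)=\frac9{32}(1-u^2)^2$, so that $\int_{-1}^1\sqrt{2W}=1$. The Allen--Cahn energy and its gradient flow are
\begin{equation}\label{eq:AC}
E_\eps(u)=\int_Me(u),\qquad e(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad \partial_su=\Delta u-\eps^{-2}W'(u).
\end{equation}
We consider only solutions with $|u|\le1$. Stationary solutions are called \emph{equilibria}, and solutions defined for all $s\in\mb R$ are called \emph{complete orbits}.

For a compact set $K=-K\subset H^1(M)\setminus\{0\}$, let $\bar\lambda\in\check H^1(K/\pm;\mb Z_2)$ be the class of the double cover. The cohomological index $\Ind K$ is the least $j\ge0$ with $\bar\lambda^j=0$. By \cite{FR}, it does not decrease under odd continuous maps, it is subadditive under unions, and it is at most $j$ if there is an odd continuous map $K\to\mb R^j\setminus\{0\}$. Also, all compact symmetric subsets of a small neighborhood of $K$ have index at most $\Ind K$. We need the following facts.

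\begin{enumerate}[(A)]
\item\label{fact:generic} There is a $C^\infty$-dense set $\mc G$ of bumpy metrics for which all non-constant equilibria are non-degenerate whenever $1/\eps\in\mb N$. This follows from \cite{Whi17} and Lemma \ref{lem:generic}. We always take $\eps$ of this form.

\item\label{fact:dey} Let $c_\eps(p)=\inf\{\max_KE_\eps:\Ind K\ge p+1\}$. By Gaspar--Guaraco \cite{GG} and Dey \cite{Dey}, $c_\eps(p)\to\omega_p$ as $\eps\to0$. By truncation, it suffices to consider sets of functions with $|u|\le1$. The width $\omega_p$ is continuous in the metric \cite{IMN}.

\item\label{fact:mult} Let the metric be bumpy, and let $v_\eps$, $\eps\to0$, be equilibria of Morse index $p$ with energies bounded above and away from zero. Along a subsequence, the measures $e(v_\eps)\,d\!\Vol$ converge to the area measure, with multiplicity one, of a two-sided minimal hypersurface $\Sigma$. See \cite[Theorem 1.7]{CM20} for $n=2$, \cite{FS} for $n=3$, and \cite[Theorem 1.4]{LLW} for $n\le6$. Moreover $\Index(\Sigma)\le p$ by \cite{Hie,Gas}, and $\Index(\Sigma)\ge p$ by \cite[Theorem 5.11]{CM20}, which holds in all dimensions.

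\item\label{fact:cells} Let the metric be in $\mc G$, and let $\eps$ be so small that $E_\eps(0)>a$. The set $\mc A$ of points on complete orbits with energy at most $a$ is compact in $C^\infty(M)$. It contains finitely many equilibria and is the disjoint union of their unstable manifolds $\mc U(v)$, and $\mc U(v)$ is homeomorphic to $\mb R^{\Index(v)}$. Call a set $\mc B$ of these equilibria \emph{descending} if $\mc B=-\mc B$ and every complete orbit starting in $\mc B$ ends in $\mc B$. Since limits of orbits are broken orbits,
\[ \mc A(\mc B):=\bigcup_{v\in\mc B}\mc U(v) \]
is compact when $\mc B$ is descending. These are standard properties of gradient parabolic flows with hyperbolic equilibria and backward uniqueness; see \cite[Section 3.8]{Hale} and \cite[Section 6.1]{Hen}.
\end{enumerate}

Here is the key estimate. Its proof occupies Section \ref{sec:index}.

\begin{theorem}\label{thm:key}
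Every metric $g$ has a $C^\infty$-neighborhood $\mc N$ and a constant $C_1$ with the following property. For $g'\in\mc G\cap\mc N$, $a\ge1$ and all small $\eps$, there are descending sets $\mc B_\eps$ of equilibria of energy at most $a$ such that:
\begin{enumerate}
\item $\Ind\mc A(\mc B_\eps)\le C_1a$;
\item if $\eps_j\to0$ and $v_j\notin\mc B_{\eps_j}$ are equilibria of energy at most $a$ whose energy measures converge to the area measure of a minimal hypersurface $\Sigma$, then no member of $\mc S_a(g')$ is a component of $\Sigma$ or is disjoint from $\Sigma$.
\end{enumerate}
\end{theorem}

We first treat generic metrics.

\begin{theorem}\label{thm:generic}
Let $g'\in\mc G\cap\mc N$ and $a>\max\{1,2\omega_p(g')\}$, and let $k$ be an integer with $C_1a\le k<p$. There is a connected two-sided $g'$-minimal hypersurface $\Sigma$ of index $p$, with $\omega_{p-k}(g')\le|\Sigma|\le\omega_p(g')$, that meets every member of $\mc S_a(g')$.
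\end{theorem}
\begin{proof}
Let $\eps$ be small, and put $b_0=c_\eps(p-k)-\eps$ and $b_1=c_\eps(p)+\eps<a$. Let $\mc E^b$ be the descending set of all equilibria of energy at most $b$. Since $E_\eps\le b_0$ on $\mc A(\mc E^{b_0})$, we have $\Ind\mc A(\mc E^{b_0})\le p-k$. By Theorem \ref{thm:key} and subadditivity,
\[ \Ind\mc A(\mc E^{b_0}\cup\mc B_\eps)\le p. \]
Next take $K\subset\{E_\eps\le b_1\}$ with $\Ind K\ge p+1$. Its $\omega$-limit set consists of complete orbits of energy at most $b_1$. So the flow, which is odd, carries $K$ into any given neighborhood of $\mc A(\mc E^{b_1})$. Hence
\[ \Ind\mc A(\mc E^{b_1}\cup\mc B_\eps)\ge p+1. \]

Pass from $\mc E^{b_0}\cup\mc B_\eps$ to $\mc E^{b_1}\cup\mc B_\eps$ by adding pairs $\pm v$ in order of increasing energy. Every intermediate set is descending. At some step, from $X$ to $X'=X\cup\mc U(v_\eps)\cup\mc U(-v_\eps)$, the class $\bar\lambda^p$ vanishes on $X/\pm$ but not on $X'/\pm$. By the exact sequence of this compact pair,
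\[ 0\ne\check H^p(X'/\pm,X/\pm;\mb Z_2)\cong H_c^p(\mc U(v_\eps);\mb Z_2). \]
Thus $v_\eps\notin\mc B_\eps$ has Morse index $p$ and energy in $(b_0,b_1]$.

Let $\eps\to0$. By (\ref{fact:dey}) and (\ref{fact:mult}) we obtain a two-sided minimal hypersurface $\Sigma$ with the stated index and area. By Theorem \ref{thm:key}, no member of $\mc S_a(g')$ is a component of $\Sigma$ or is disjoint from it. By Lemma \ref{lem:between}, $\Sigma$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $b=2\omega_p(g)$ and $a=b+2$. Since $\omega_p=O(p^{1/(n+1)})$, we can choose $C$ so that $k=\lceil Cp^{1/(n+1)}\rceil\ge C_1a$ for all $p$. Fix any $p>k$; in particular $p\ge2$.

Call a $g'$-minimal hypersurface \emph{admissible for $g'$} if it is connected, two-sided and satisfies \eqref{eq:main} in the metric $g'$. Since $p\ge2$, it is then unstable. By (\ref{fact:sharp}) and the continuity of widths and of Jacobi eigenvalues, we have:
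\begin{itemize}
\item[($*$)] If $\Sigma_j$ is admissible for $g_j$ and $g_j\to g'$, then a subsequence converges to some $m\Sigma$, with $\Sigma$ connected, $\Index(\Sigma)\le p$ and $m|\Sigma|\in[\omega_{p-k}(g'),\omega_p(g')]$. Either $\Sigma\in\mc S(g')$, or $m=1$ and $\Sigma$ is admissible for $g'$.
\end{itemize}
Let $\mc F_0\subset\mc S_b(g)$ be given by Lemma \ref{lem:finite}. Call $S$ \emph{exceptional} if it is a resonant member of $\mc F_0$ and some integer multiple of $|S|$ lies in $[\omega_{p-k}(g),\omega_p(g)]$. Let $\mc F$ be any finite set with $\mc F_0\subset\mc F\subset\mc S_b(g)$, and define $g_\sigma$ by \eqref{eq:gsigma}.

\medskip
\noindent\emph{Step 1: the metrics $g_\sigma$.}
Fix a small $\sigma>0$ and take $g_j\in\mc G$ with $g_j\to g_\sigma$. For $S\in\mc F\cap\mc S^+$, the cover $\wti S$ is strictly stable for $g_\sigma$. By the implicit function theorem, $S$ is the smooth limit of some $S^j\in\mc S_a(g_j)$. Theorem \ref{thm:generic} gives $\Sigma_j$, admissible for $g_j$, that meets every $S^j$. Let $\Sigma_\sigma$ be the support of a limit as in ($*$). It meets every member of $\mc F\cap\mc S^+$.

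We claim that $\Sigma_\sigma\notin\mc F$. Suppose that $\Sigma_\sigma=S\in\mc F\cap\mc S^+$. By strict stability, the $S^j$ have collars of uniform width in which $tc(t)>0$ for $t\ne0$. For large $j$, $\Sigma_j$ lies in such a collar. The maximum principle gives $\Sigma_j=S^j$, although $\Sigma_j$ is unstable. Now suppose that $\Sigma_\sigma=S\in\mc F\cap\mc S^-$. For $g_\sigma$ the cover $\wti S$ has index one and nullity zero. So $S$ is neither in $\mc S(g_\sigma)$ nor admissible, contrary to ($*$).

\medskip
\noindent\emph{Step 2: there is a hypersurface, admissible for $g$ or exceptional, that meets every member of $\mc F\cap\mc S^+$.}
Let $\sigma_i\to0$. By a diagonal argument, a subsequence of $\Sigma_{\sigma_i}$ has the same Hausdorff limit $\Sigma$ as a sequence of admissible hypersurfaces for metrics tending to $g$. So ($*$) applies to $\Sigma$, and $\Sigma$ meets every member of $\mc F\cap\mc S^+$. If $\Sigma$ is not admissible, then $\Sigma\in\mc S_b(g)$, and Lemma \ref{lem:finite} gives $\Sigma\in\mc F_0$. Since $\Sigma_{\sigma_i}\ne\Sigma$ by Step 1, Proposition \ref{prop:nocollapse} shows that $\Sigma$ is resonant. Hence it is exceptional.

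\medskip
\noindent\emph{Step 3: the intersection property.}
Apply Step 2 to an increasing sequence of finite sets $\mc F^i$ whose union contains a Hausdorff-dense subset of $\mc S_b(g)\cap\mc S^+$. Call the resulting hypersurfaces $\Sigma^i$. If infinitely many are exceptional, we pass to a constant subsequence. Otherwise we take a limit by ($*$). The argument of Step 2, now with $\mc F=\mc F_0$ and $\sigma_i=0$, shows that this limit is admissible or exceptional. In either case we obtain an admissible or exceptional $\Sigma$ that meets every member of $\mc S_b(g)\cap\mc S^+$.

Suppose that a minimal hypersurface $\Sigma'$ is disjoint from $\Sigma$. Apply Lemma \ref{lem:between} to $\Sigma\cup\Sigma'$ with $\Sigma_0=\Sigma$. It gives $\Gamma\in\mc S_b(g)$, not a peak, that is equal to $\Sigma$ or disjoint from it. Equality is impossible because $\Sigma$ is unstable or a peak. Disjointness is impossible because $\Gamma\in\mc S^+$. This proves Theorem \ref{thm:general}, and with it Theorem \ref{thm:main}.
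\end{proof}

\section{Upper bounds for the cohomological index}\label{sec:index}

We now prove Theorem \ref{thm:key}. Only the constants in Section \ref{ss:plates} need to be uniform in the metric and independent of $a$.

\subsection{Counting sign changes}\label{ss:plates}
By (\ref{fact:curv}), there are a neighborhood $\mc N$ of $g$, consisting of uniformly equivalent metrics, and $\Lambda>0$ such that $|A|_g\le\Lambda$ on every member of $\mc S(g')$, for all $g'\in\mc N$. A closed hypersurface with $|A|_g\le\Lambda+1$ contains a nearly flat graph of a definite size over each of its tangent planes. The Grassmann bundle of $M$ is compact. So there are finitely many embeddings
\[ \psi_1,\dots,\psi_J:\overline{B^n}\times[-1,1]\to M \]
such that each of these hypersurfaces contains a \emph{plate}. By this we mean the image under some $\psi_\alpha$ of the graph of a continuous function $f:\overline{B^n}\to(-1,1)$.

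The next proof uses the classical relation between sign changes and moments; compare \cite{HR}.

\begin{lemma}\label{lem:plates}
There is $C_1$ such that the following holds for all $g'\in\mc N$, $\eps>0$ and $a\ge1$. Let $K=-K$ be compact in $C^1(M)$. Suppose that each $u\in K$ satisfies $E_\eps(u)\le a$, and $|u|>\frac12$ on some plate. Then $\Ind K\le C_1a$.
\end{lemma}
\begin{proof}
By compactness, finitely many plates $D_l=\psi_{\alpha(l)}(\operatorname{graph}f_l)$ suffice for all $u\in K$. Put $z_l=f_l(0)$ and
\[ \chi_l(u)=\big(\min_{D_l}u-\tfrac12\big)_+-\big(\min_{D_l}(-u)-\tfrac12\big)_+,\qquad \nu_\alpha(u)=\sum_{\alpha(l)=\alpha}\chi_l(u)\,\delta_{z_l}. \]
The functions $\chi_l$ are odd and continuous, and have no common zero on $K$. If $\chi_l(u)$ and $\chi_{l'}(u)$ have opposite signs, then $D_l\cap D_{l'}=\emptyset$. Hence no cancellation occurs in the signed measures $\nu_\alpha(u)$, and at least one of them is non-zero.

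Suppose that $\nu_\alpha(u)\ne0$ changes sign exactly $m$ times along $(-1,1)$. Choose $m+1$ of its plates with increasing $z_l$ and alternating signs. Consecutive ones are disjoint graphs over a connected set, so all $m+1$ graphs are ordered. Thus $u$ crosses the interval $[-\frac12,\frac12]$ at least $m$ times on every vertical segment of the box $\psi_\alpha$. By Fubini's theorem,
\[ a\ge\int_M\sqrt{2W(u)}\,|\nabla u|\ge c_1m, \]
where $c_1>0$ depends only on $\mc N$ and the boxes. So $m\le N:=\lfloor a/c_1\rfloor$.

Some polynomial of degree $m$ has the same sign as $\nu_\alpha(u)$ at each atom, and so has positive integral against $\nu_\alpha(u)$. Therefore the odd continuous map
\[ u\longmapsto\Big(\int z^i\,d\nu_\alpha(u)\Big)_{1\le\alpha\le J,\ 0\le i\le N} \]
has no zero on $K$. It follows that $\Ind K\le J(N+1)\le C_1a$.
\end{proof}

\subsection{An empty slab}
From now on we fix the metric $g'\in\mc G\cap\mc N$, the bound $a$, and $\Gamma\in\mc S_a(g')$. Since $g'$ is bumpy, $\lambda_1>0$. Take the collar of $\Gamma$ so thin that its leaves satisfy $|A|_g\le\Lambda+1$, and $\mk h>0$ for $t>0$. Let $\theta_0\in(0,1]$ be the constant of Lemma \ref{lem:slow}. Denote by $\mc V$ the class of stationary rectifiable $n$-varifolds in the collar that have mass at most $2a$, are supported in $\{t\ge0\}$, and have density at least $\theta_0$ at every point of their support with $t>0$.

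The following is a uniform version of a consequence of the strong maximum principle; compare \cite{Whi10}.

\begin{lemma}\label{lem:empty}
There is $r>0$ such that the support of every $V\in\mc V$ misses $\{0<t<3r\}$.
\end{lemma}
\begin{proof}
Let $V\in\mc V$, and let $V'$ be its restriction to $\{t>0\}$. We first show that $V'$ is stationary in the whole collar. Put $m(\delta)=\|V\|(\{0<t<2\delta\})$, which tends to $0$ with $\delta$. Use \eqref{eq:div} with $f=(2\delta-t)_+$. Since $|\mk h|\le Ct$, for small $\delta$ we get
\[ \int_{\{t<2\delta\}}|\nabla^\Pi t|^2\,dV\le C\delta^2m(\delta). \]
Let $\chi_\delta(t)$ increase from $0$ to $1$ on $[\delta,2\delta]$, with $\chi_\delta'\le2/\delta$. By the Cauchy--Schwarz inequality, $\int|\nabla^\Pi\chi_\delta|\,dV\le Cm(\delta)\to0$. Testing $V$ with fields $\chi_\delta X$ now shows that $V'$ is stationary.

By upper semicontinuity, $V'$ has density at least $\theta_0$ on all of its support. If the support touched $\wti\Gamma=\{t=0\}$, it would contain $\wti\Gamma$, by the strong maximum principle of Solomon--White \cite{SW}. Then $\|V'\|(\wti\Gamma)>0$, which is false. So $\spt V$ misses $\{0<t<\rho\}$ for some $\rho=\rho(V)>0$.

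Suppose that there is no uniform $r$. Take $V_i\in\mc V$ such that $\spt V_i'$ has points with $t\to0$. A subsequence of the $V_i'$ converges to some $V_\infty\in\mc V$, and the supports converge because of the density bound. By the previous paragraph, $\spt V_\infty$ misses some leaf $\{t=\rho\}$ with $\rho>0$. So does $\spt V_i'$ for large $i$. The part of $V_i'$ below this leaf is then a non-zero stationary varifold with compact support in $\{t>0\}$. But \eqref{eq:div} gives $\dv_\Pi(e^{Lt}\partial_t)>0$ there for all $\Pi$, if $L$ is large. This is a contradiction.
\end{proof}

\subsection{Persistence along the flow}
By \eqref{eq:speed} there is $C_0$ with $|H/\phi-\lambda_1t|<C_0t^2$ for $t>0$. Fix $r<\lambda_1/(4C_0)$ as in Lemma \ref{lem:empty}, and set
\[ P_\Gamma=\{r\le t\le2r\}\subset M. \]
For a solution $u$ of \eqref{eq:AC}, write $\mu_s=e(u(\cdot,s))\,d\!\Vol$. A slab with little energy drifts toward $\Gamma$ and becomes thin, so a barrier argument controls it only for a bounded time. The second part of the next proposition says that by then the original slab has been emptied again.

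\begin{proposition}\label{prop:persist}
There are $\tau>1$ and $\eps_0>0$ with the following property. Let $\eps<\eps_0$, and let $u$ be a complete orbit of energy at most $a$ with $\mu_0(P_\Gamma)\le2\sqrt\eps$. Then:
\begin{enumerate}
\item for every $s\in[1,\tau+1]$, we have $|u(\cdot,s)|>\frac12$ on some leaf of the collar with $t>0$;
\item $\mu_s(P_\Gamma)\le\sqrt\eps$ for some $s\in[1,\tau]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Define $t_\pm(s)$ by
\[ t_\pm'=-\lambda_1t_\pm\mp C_0t_\pm^2,\qquad t_-(0)=r,\quad t_+(0)=2r. \]
The reciprocals $y_\pm=1/t_\pm$ satisfy $y_\pm'=\lambda_1y_\pm\pm C_0$, and $(y_--y_+)(0)>2C_0/\lambda_1$. Hence $0<t_-<t_+$ for all $s\ge0$, and $t_+(s)\to0$ as $s\to\infty$. Put
\[ f=(t-t_-)(t_+-t),\qquad\zeta=(f_+)^3. \]
On $\{t=t_\pm\}$ we have $\nabla f\ne0$ and
\[ \partial_sf-\tr_{S_t}\nabla^2f=\pm(t_+-t_-)(t_\pm'+H/\phi)<0, \]
where $S_t$ is the leaf. Let $\Pi$ be an $n$-plane or the whole tangent space. Where $f>0$,
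\[ \partial_s\zeta-\tr_\Pi\nabla^2\zeta=3f\big[f(\partial_sf-\tr_\Pi\nabla^2f)-2|\nabla^\Pi f|^2\big]. \]
On a bounded time interval the bracket is negative when $f$ is small. Indeed, the first term is negative if $\Pi$ is close to the tangent plane of the leaf, and otherwise the second term dominates. So for any $\tau$ we have $\partial_s\zeta-\tr_\Pi\nabla^2\zeta\le C_\tau\zeta$ on $[0,\tau+1]$. Lemma \ref{lem:barrier} now gives
\begin{equation}\label{eq:smallslab}
\int\zeta\,d\mu_s\le C_\tau\sqrt\eps\qquad\text{for }0\le s\le\tau+1.
\end{equation}
For $1\le s\le\tau+1$, the function $\zeta$ is bounded below on a space-time neighborhood of the middle leaf $\{2t=t_-(s)+t_+(s)\}$, of a size depending on $\tau$ but not on $\eps$. By \eqref{eq:smallslab} and Lemma \ref{lem:clear}, $|u(\cdot,s)|>\frac12$ on this leaf if $\eps$ is small in terms of $\tau$. Thus (1) holds for any choice of $\tau$.

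It remains to find $\tau$ for which (2) holds. Suppose that for every integer $j$, (2) fails with $\tau=6j$ for arbitrarily small $\eps$. Let $N_s$ be the middle third of the slab $\{t_-(s)<t<t_+(s)\}$. By \eqref{eq:smallslab}, we can choose counterexamples $u_j$ with $\eps_j\to0$ so fast that
\begin{equation}\label{eq:third}
\mu_{j,s}(N_s)\le\frac{t_+(s)-t_-(s)}j\qquad\text{for }0\le s\le6j.
\end{equation}
On some interval $I_j\subset[3j,6j]$ of length $3$, the energy of $u_j$ drops by at most $a/j$. Lemma \ref{lem:slow}, applied on these intervals, gives a stationary limit varifold $V$. We lift it to the collar.

Let $\chi_s(t)$ be $0$ below $N_s$ and $1$ above $N_s$, with $0\le\chi_s\le1$ and $|\nabla\chi_s|\le C/(t_+-t_-)$. Let $T_j$ be the stress tensor \eqref{eq:stress} of $u_j$. For a vector field $X$ with compact support in the collar, use \eqref{eq:firstvar} with $\chi_sX$. By \eqref{eq:third} and the bound on the energy drop,
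\[ \Big|\int_{I_j}\!\int\chi_s\langle T_j,\nabla X\rangle\Big|\le\frac Cj+\frac C{\sqrt j}. \]
The discrepancy of $u_j$ tends to zero in $L^1$, by Lemma \ref{lem:slow}. So along a subsequence the time averages of $\chi_sT_j$ converge to the stress tensor of a stationary varifold $V^+\le V$. Since $t_+\to0$ on $I_j$, this varifold is supported in $\{t\ge0\}$ and agrees with $V$ on $\{t>0\}$. Hence $V^+\in\mc V$, and Lemma \ref{lem:empty} shows that $\spt V$ misses $P_\Gamma$.

By the last assertion of Lemma \ref{lem:slow}, for large $j$ there is $s\in I_j$ with $\mu_{j,s}(P_\Gamma)\le C\eps_j<\sqrt{\eps_j}$. This contradicts the choice of $u_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Take $\mc N$ and $C_1$ from Section \ref{ss:plates}. The set $\mc S_a(g')$ is finite by Lemma \ref{lem:finite}, so for small $\eps$ Proposition \ref{prop:persist} applies to all its members. Let $\mc B_\eps$ be the set of equilibria $v$ of energy at most $a$ such that
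\[ \int_{P_\Gamma}e(v)\le\sqrt\eps\qquad\text{for some }\Gamma\in\mc S_a(g'). \]

Let $u$ be a complete orbit, possibly constant, that starts at such a $v$. Then $\mu_{s_0}(P_\Gamma)\le2\sqrt\eps$ for all sufficiently negative $s_0$. Iterating Proposition \ref{prop:persist}(2), we find times $s_0<s_1<s_2<\cdots$ with $1\le s_{i+1}-s_i\le\tau$ and $\mu_{s_i}(P_\Gamma)\le\sqrt\eps$ for $i\ge1$. Hence $u$ ends in $\mc B_\eps$, and $\mc B_\eps$ is descending.

The intervals $[s_i+1,s_i+\tau+1]$ cover $[s_0+1,\infty)$, and $s_0$ can be taken arbitrarily negative. By Proposition \ref{prop:persist}(1), at every time we have $|u|>\frac12$ on some leaf, and hence on some plate. Lemma \ref{lem:plates} gives $\Ind\mc A(\mc B_\eps)\le C_1a$.

Finally, let $v_j$ and $\Sigma$ be as in (2), and suppose that $\Gamma\in\mc S_a(g')$ is a component of $\Sigma$ or is disjoint from $\Sigma$. Then the part of $\Sigma$ in $\{t>0\}$ belongs to $\mc V$. By Lemma \ref{lem:empty}, $\Sigma$ misses $P_\Gamma$. Lemma \ref{lem:slow}, applied to the constant orbits $v_j$, gives $\int_{P_\Gamma}e(v_j)\le C\eps_j$ along a subsequence. So $v_j\in\mc B_{\eps_j}$ for some large $j$, a contradiction.
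\end{proof}

\appendix

\section{The Allen--Cahn flow}\label{app:flow}

The results here are versions of estimates of Ilmanen \cite{Ilm}; see also \cite{HT,PP}. We prove them for complete orbits, where no assumption on initial data is needed. Fix the metric and $a$. Let $\eps\le1$, and let $u$ be a complete orbit of energy at most $a$. Constants depend only on the metric and $a$ unless otherwise stated.

Let $\Pi$ be the $n$-plane orthogonal to $\nabla u$, identified with the projection onto it. The discrepancy and the stress tensor are
\begin{equation}\label{eq:stress}
\xi=\frac\eps2|\nabla u|^2-\frac{W(u)}\eps,\qquad T=e\,g-\eps\,du\otimes du=\eps|\nabla u|^2\,\Pi-\xi g.
\end{equation}
Note that $e=\eps|\nabla u|^2-\xi$. Integration by parts gives, for vector fields $X$ and functions $\zeta$,
\begin{gather}
\int\langle T,\nabla X\rangle=\int\eps\,\partial_su\,\langle\nabla u,X\rangle,\label{eq:firstvar}\\
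\frac d{ds}\int\zeta\,d\mu_s=\int e\,\partial_s\zeta-\eps\zeta(\partial_su)^2-\eps\,\partial_su\,\langle\nabla u,\nabla\zeta\rangle.\label{eq:energy}
\end{gather}

\begin{lemma}\label{lem:disc}
We have $\xi\le C\eps$.
\end{lemma}
\begin{proof}
Choose $\kappa>0$ with $\Ric>-\kappa g$. Put $F=W/\eps^2$, $G(u)=\frac\kappa2(1-u^2)$ and $Q=\frac12|\nabla u|^2-F(u)-G(u)$. By Bochner's formula,
\[ (\Delta-\partial_s)Q=|\nabla^2u|^2+(\Ric+\kappa g)(\nabla u,\nabla u)-(F'+G')F'. \]
For fixed $\eps$, parabolic estimates show that the supremum of $Q$ over all points, times and complete orbits is attained. Suppose that it is positive. At a maximum, $\nabla u\ne0$ and $\nabla^2u(\nabla u)=(F'+G')\nabla u$, so $|\nabla^2u|^2\ge(F'+G')^2$. Then $(\Delta-\partial_s)Q>(F'+G')G'\ge0$, because $F'$ and $G'$ both have the sign of $-u$. This is impossible. Hence $Q\le0$ and $\xi\le\kappa\eps/2$.
\end{proof}

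\begin{lemma}\label{lem:barrier}
Let $\zeta\ge0$ be $C^2$ on $M\times[0,\tau]$. Suppose that $\partial_s\zeta-\tr_\Pi\nabla^2\zeta\le L\zeta$, with $L\ge0$, whenever $\Pi$ is an $n$-plane or a whole tangent space. Then $\int\zeta\,d\mu_s\le C(\zeta,L,\tau)\big(\int\zeta\,d\mu_0+\eps\big)$ for $0\le s\le\tau$.
\end{lemma}
\begin{proof}
By \eqref{eq:energy} and \eqref{eq:firstvar},
\[ \frac d{ds}\int\zeta\,d\mu_s\le\int\eps|\nabla u|^2(\partial_s\zeta-\tr_\Pi\nabla^2\zeta)-\xi(\partial_s\zeta-\Delta\zeta). \]
We have $\eps|\nabla u|^2\le2e$ and $-e\le\xi\le C\eps$. So the right side is at most $3L\int\zeta\,d\mu_s+C(\zeta)\eps$. Now apply Gronwall's inequality.
\end{proof}

\begin{lemma}\label{lem:clear}
There are $c,R>0$ and $\rho_0\in(0,\frac12)$ such that if $|u(x,s_0)|\le\frac12$, then $\mu_{s_0-\rho^2}(B_{R\rho}(x))\ge c\rho^n$ for all $\eps\le\rho\le\rho_0$.
\end{lemma}
\begin{proof}
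Let $\vartheta=s_0-s\in(0,1]$, and let $h$ be the heat kernel at time $\vartheta$ with pole $x$. Put $\zeta=\sqrt\vartheta\,h$ and $Z(\vartheta)=\int\zeta\,d\mu_s$. Then $(\partial_s+\Delta)\zeta=-\zeta/(2\vartheta)$. Combine \eqref{eq:energy} with \eqref{eq:firstvar} for $X=\nabla\zeta$, and complete the square. This gives
\[ -Z'\le-\int\frac{\zeta e}{2\vartheta}-\int\eps\zeta\,\nabla^2\log h(\nabla u,\nabla u). \]
By Hamilton \cite{Ham}, there are $B$ and $C$ such that $h\le B\vartheta^{-(n+1)/2}$ and
\[ \nabla^2\log h\ge-\Big[\frac1{2\vartheta}+C\Big(1+\log\frac B{\vartheta^{(n+1)/2}h}\Big)\Big]g. \]
Using $h(1-\log h)\le1$ and Lemma \ref{lem:disc}, we obtain
\[ -Z'\le\int\frac{\zeta\xi}{2\vartheta}+C+C(1+|\log\vartheta|)Z\le C\vartheta^{-1/2}+C(1+|\log\vartheta|)Z. \]
Therefore
\begin{equation}\label{eq:mono}
Z(\vartheta_1)\le C\big(Z(\vartheta_2)+\sqrt{\vartheta_2}\big)\qquad\text{for }0<\vartheta_1\le\vartheta_2\le1.
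\end{equation}
This holds for every $(x,s_0)$. Taking $\vartheta_2=1$ shows that $\mu_s(B_\rho(y))\le C\rho^n$ for all $y$, $s$ and $\rho$.

Now suppose that $|u(x,s_0)|\le\frac12$. Parabolic estimates give $|\nabla u|\le C/\eps$ and $|\partial_su|\le C/\eps^2$. So for a small fixed $\delta$, we have $|u|\le\frac34$ on $B_{\delta\eps}(x)$ at time $s_0-\delta^2\eps^2$. Hence $Z(\delta^2\eps^2)$ is bounded below by a positive constant. By \eqref{eq:mono}, so is $Z(\rho^2)$ for $\eps\le\rho\le\rho_0$, if $\rho_0$ is small. By the Gaussian upper bound for $h$ and the upper density bound, the complement of $B_{R\rho}(x)$ contributes at most half of this constant when $R$ is large. Since $\zeta\le C\rho^{-n}$ at $\vartheta=\rho^2$, the lemma follows.
\end{proof}

The stress tensor of a varifold $V$ is the measure $T_V$ defined by $\int\langle\beta,dT_V\rangle=\int\tr_\Pi\beta\,dV$ for continuous $2$-tensors $\beta$. It is divergence free exactly when $V$ is stationary.

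\begin{lemma}\label{lem:slow}
There is $\theta_0\in(0,1]$ with the following property. Let $\eps_j\to0$, and let $u_j$ be complete orbits of energy at most $a$ whose energy drops on $[0,3]$ tend to zero. Along a subsequence, $\xi_j\to0$ in $L^1(M\times[0,3])$ and $\frac13\int_0^3T_j\,ds\rightharpoonup T_V$. Here $V$ is a stationary rectifiable varifold with density at least $\theta_0$ on its support, and $\mu_{j,s}\rightharpoonup\|V\|$ for $0\le s\le3$. For each compact $K$ disjoint from $\spt V$ and all large $j$,
\begin{equation}\label{eq:pure}
\int_1^2\mu_{j,s}(K)\,ds\le C_K\eps_j.
\end{equation}
\end{lemma}
\begin{proof}
The energy drop equals $\int_0^3\!\int\eps_j(\partial_su_j)^2$. So by \eqref{eq:energy}, along a subsequence $\mu_{j,s}$ converges to a single measure $\mu$, uniformly for $s\in[0,3]$. Let $N$ be the closed set of subsequential limits of points $x_j$ such that $|u_j(x_j,s_j)|\le\frac12$ for some $s_j\in[\frac12,3]$. By Lemma \ref{lem:clear}, the lower $n$-density of $\mu$ on $N$ is at least a fixed $\theta_0>0$. In particular $N$ has zero volume.

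Let $K$ be compact and disjoint from $N$. For large $j$ we have $|u_j|>\frac12$ on $U\times[\frac12,3]$, where $U$ is a fixed neighborhood of $K$. There $y=u_j-\operatorname{sgn}u_j$ is smooth and $W'(u_j)y\ge W(u_j)$. Let $\zeta\ge0$ be a cutoff function supported in $U\times(\frac12,3)$ and equal to $1$ on $K\times[1,2]$. Multiplying the equation by $\eps_j\zeta y$ gives
\[ \iint\zeta\Big(\eps_j|\nabla u_j|^2+\frac{W'(u_j)y}{\eps_j}\Big)=\frac{\eps_j}2\iint y^2(\partial_s+\Delta)\zeta\le C_K\eps_j. \]
This proves \eqref{eq:pure} for such $K$, and shows that $\spt\mu=N$.

By \eqref{eq:stress} and Lemma \ref{lem:disc}, a subsequence of the averaged tensors $T_j$ converges to $T=T_V+\nu g$. Here $V$ is a varifold, $\nu\ge0$ is the limit of the averages of $|\xi_j|$, and $\mu=\|V\|+\nu$. By \eqref{eq:firstvar}, $\dv T=0$. The measure $T$ is supported on $N$, so it is singular with respect to volume. By De Philippis--Rindler \cite{DR}, if the divergence of a square-matrix-valued measure is a measure, then the polar of its singular part is non-invertible almost everywhere. Since $T\ge\nu g$, it follows that $\nu=0$. Thus $V$ is stationary and $\|V\|=\mu$. It is rectifiable by Allard's theorem \cite[Theorem 42.4]{Si}.
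\end{proof}

\section{Non-degenerate equilibria}\label{app:generic}

The following is a routine transversality statement; compare \cite{Smi}.

\begin{lemma}\label{lem:generic}
For each $\eps>0$, all non-constant equilibria are non-degenerate for a $C^\infty$-residual set of metrics.
\end{lemma}
\begin{proof}
Consider the map $(g,u)\mapsto\eps^2\Delta_gu-W'(u)$, for metrics of a high finite regularity and non-constant $u$. It is Fredholm of index zero in $u$. At a zero, let $w$ annihilate the image of its differential. Then $\eps^2\Delta w=W''(u)w$, and $\int\beta(\nabla u,\nabla w)=0$ for every trace-free symmetric tensor $\beta$. So the symmetric product of $du$ and $dw$ is a multiple of $g$ at each point. Its rank is at most $2<n+1$, so it vanishes.

Hence $dw=0$ on the non-empty open set $\{du\ne0\}$. There $W''(u)w=0$, and so $w=0$. By unique continuation $w\equiv0$, and the differential is surjective. The Sard--Smale theorem gives the claim in each finite regularity. For $\delta>0$, the equilibria with $\max u-\min u\ge\delta$ form a compact set, so their non-degeneracy is an open condition on the metric. This condition is therefore open and dense among smooth metrics. Intersecting over $\delta=1/j$ proves the lemma.
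\end{proof}

\end{document}
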